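\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sS}{\mathsf S}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\Env}{\mathbf{Env}}
\newcommand{\xin}{x_{\rm in}}
\newcommand{\xout}{x_{\rm out}}

\begin{document}
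\title[Environment seen from geodesics in FPP]{Environment seen from geodesics in first passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geodesic of first passage percolation on $\Z^d$ seeks out small edge weights, so the environment around it is not typical. Hoffman asked whether the environment rooted at a uniformly chosen vertex of a long geodesic has a limiting law. We prove that it does, in every dimension $d\ge2$ and every direction, for a class of continuous weight distributions that includes the exponential and the uniform ones. Nothing is assumed about the limit shape or the size of the fluctuations. We also obtain a law of large numbers for the number of edges of the geodesic, a problem going back to Hammersley and Welsh. The proof constructs, at arbitrarily large scales, bottlenecks that occur with probability bounded away from zero and capture a passing geodesic. They replace the scale invariant coalescence events used for the same question in Liouville quantum gravity.
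\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

First passage percolation (FPP) assigns independent random lengths to the edges of $\Z^d$ and studies the resulting metric. It was introduced by Hammersley and Welsh \cite{HW65}. Subadditivity shows that at large distances the metric is close to a deterministic norm \cite{CD81}, but it says little about the shortest paths. A geodesic is selected by optimizing over the whole environment, and its statistics are not subadditive. The following question of Hoffman \cite[Problem 4.4]{AIM} asks for their law of large numbers.

\begin{question}\label{q1}
Root the environment at a uniformly chosen vertex of the geodesic from $0$ to $(n,0,\dots,0)$. Does its law converge as $n\to\infty$?
\end{question}

The most basic statistic was already considered in \cite[Section 8.2]{HW65}; see also \cite{ADH17}.

\begin{question}\label{q2}
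Does the number of edges of this geodesic, divided by $n$, converge?
\end{question}

Question \ref{q1} motivated the work of Basu, Bhatia and Ganguly \cite{BBG21}, who settled an analogue in Liouville quantum gravity. There, scale invariance provides coalescence points at a positive fraction of all scales, and the geodesic regenerates at them. The lattice model has no exact scaling, and for $d\ge3$ there is no planarity to force paths together. In this paper we answer both questions on the lattice.

\subsection{Definitions and notations}
Fix $d\ge2$. An environment $\omega=(\tau_e)$ gives a weight in $(0,\infty)$ to each nearest neighbour edge of $\Z^d$. We use the product topology, and $\theta_z\omega$ is $\omega$ seen from $z$. The weights are i.i.d.\ under $\P$, and we assume throughout that
\begin{equation}\label{ass}
\tau_e=\psi(\zeta_e),\qquad \psi:\R\to(0,\infty)\text{ is strictly increasing and }C^2,\qquad \sup\psi''<\infty,
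\end{equation}
where the $\zeta_e$ are standard Gaussian. With $\Phi$ the Gaussian distribution function, $\psi=-\log(1-\Phi)$ gives the exponential law and $\psi=\Phi$ gives the uniform law. Every law with a positive $C^1$ density on a compact subinterval of $[0,\infty)$ also satisfies \eqref{ass}. Under \eqref{ass} the weights have no atoms and have an exponential moment.

For a path $\pi$, let $|\pi|$ be its number of edges, $T(\pi)$ its total weight and $\pi[x,y]$ its part between $x$ and $y$. The geodesic $\Gamma(x,y)$ is the a.s.\ unique path from $x$ to $y$ of least weight, and $T(x,y)$ is that weight. There is a norm $\mu$ such that a.s.\ $T(0,x)=\mu(x)+o(|x|)$. The \emph{empirical environment} is the random probability measure
\[
\Env_x=\frac1{|\Gamma(0,x)|+1}\sum_{z\in\Gamma(0,x)}\delta_{\theta_z\omega}.
\]
A sequence $x_n\in\Z^d$ has \emph{direction} $u\in\mathbb S^{d-1}$ if $|x_n|\to\infty$ and $x_n/|x_n|\to u$.

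\subsection{Main results}

\noindent\textbf{Convergence of the empirical environment:} Our first result answers Question \ref{q1}.

\begin{maintheorem}\label{main1}
There is a weakly continuous family of deterministic probability measures $(\nu_u)_{u\in\mathbb S^{d-1}}$ such that almost surely, for every $u$ and every sequence $x_n$ with direction $u$,
\[
\Env_{x_n}\to\nu_u\quad\text{weakly}.
\]
\end{maintheorem}

\noindent\textbf{Convergence of the length:} The second answers Question \ref{q2}.

\begin{maintheorem}\label{main2}
There is a continuous function $\varrho:\mathbb S^{d-1}\to[1,\infty)$ such that almost surely, for every $u$ and every sequence $x_n$ with direction $u$, we have $|\Gamma(0,x_n)|/|x_n|\to\varrho(u)$.
\end{maintheorem}

\noindent\textbf{Differentiability of the time constant:} A \emph{local observable} is a translation covariant family of measurable functions $f_e(\omega)\in[-1,1]$, where $f_e$ depends only on the weights within a fixed distance of $e$. For $|t|\le1/2$ put
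\[
F(\pi)=\sum_{e\in\pi}\tau_ef_e,\qquad T^t(\pi)=T(\pi)+tF(\pi),
\]
and let $\mu_t$ be the limiting norm of the metric $T^t$. Both theorems will be deduced from the next one.

\begin{maintheorem}\label{main3}
For every local observable and every $x\in\R^d$, the function $t\mapsto\mu_t(x)$ is differentiable at $t=0$.
\end{maintheorem}

\begin{remark}
Theorems \ref{main1} and \ref{main2} apply along every infinite geodesic from $0$ that has a direction. The proof gives neither a rate of convergence nor a formula for $\nu_u$. Some assumption on the weights is needed, since an atom at zero can destroy convergence \cite{Bat20}. We do not treat continuous laws outside \eqref{ass}.
\end{remark}

\section{Idea of proofs}

\subsection{Proof sketch for Theorem \ref{main3}}
The function $t\mapsto\mu_t$ is concave. If it had a corner at $0$, long geodesics for small $t>0$ and for small $t<0$ would have different averages of $f$. We shall show that both kinds of geodesic contain a positive density of copies of one long random segment. A segment cannot have two different averages.

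The segment is a \emph{bottleneck}: a path in a slab that is much faster than a typical crossing. We cut the environment along a hyperplane and insert the slab, aligned with the place where the old geodesic crosses. Inserting an i.i.d.\ slab produces an i.i.d.\ environment, so on average it yields no saving. By the Harris inequality, the weights off the bottleneck are no smaller than i.i.d.\ ones. The new geodesic can therefore realize the saving only by using the bottleneck.

\subsection{The scales at which bottlenecks exist}
We need bottlenecks at arbitrarily large scales, with probability bounded below. Let $a(L)$ be, roughly, the largest saving available within distance $L$ with probability $e^{-CK}$, where $K$ is a parameter. Suppose that below the scale $L$, the function $a$ decays at least like the power $1/K$. A chaining argument then controls all the connections we need and produces a bottleneck of probability $e^{-C'K}$. So it suffices to find one $K$ for which $a(L)L^{-1/K}$ is unbounded.

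Suppose that it is bounded. Then there is still one scale with bottlenecks, and the centred passage time along a geodesic stays of the same order over $J$ further scales, for $J$ any fixed multiple of $K$. Insert two bottlenecks at a random position, with or without a third between them. The two geodesics agree outside the inserted slab, and their centred passage times differ by a step. One of them therefore shows a step at many of the $J$ scales. A bounded function can do this only at a fraction $e^{-cJ}$ of all positions, while the insertion costs only $e^{-3C'K}$. This is a contradiction.

\subsection{Related work on empirical distributions}
The link between differentiability and geodesic statistics goes back to \cite{HW65}, where concavity gives convergence of the length for all but countably many shifts of the weights; see also \cite{KRS23}. Bates \cite{Bat20} developed it into a variational formula, and proved that the empirical law of the weights on the geodesic converges for dense families of distributions. These arguments do not decide the question for a prescribed continuous law. Tail bounds for subsequential limits are in \cite{JLS20}. Among exactly solvable models, the limit has been identified for exponential last passage percolation \cite{MSZ21} and for the directed landscape \cite{DSV20}.

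Several of our tools have antecedents. Forcing a geodesic through a planted pattern is the idea of van den Berg and Kesten \cite{BK93}, and a version at macroscopic scales drives the uniqueness proof of Gwynne and Miller \cite{GM21}. Section \ref{s:scales} draws on Alexander's convex hull method \cite{Ale97}, on Burago's use of topology to recombine pieces of a geodesic \cite{Bur92}, and on the percolation arguments of \cite{BSS23} for rotationally invariant models. The excess over a supporting functional also plays a central role in the recent preprint \cite{OAI26} on the planar exponential limit shape, whose results we do not use. Lemma \ref{l:extra} is a substitute, for semiconcave functions, for the consequence of Ehrhard's inequality exploited in \cite{PV18}.

\subsection*{Organisation of the paper}
Section \ref{s:prelim} lists the inputs and proves a Gaussian tail estimate. Section \ref{s:scales} develops the geometry at a single scale. Bottlenecks are built in Section \ref{s:bottle} and inserted in Section \ref{s:insert}. Section \ref{s:large} shows that they exist at arbitrarily large scales, and Section \ref{s:final} proves the main theorems.

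\section{Preliminaries}\label{s:prelim}

\subsection{The excess of a path}
Fix $u\in\R^d$ with $\mu(u)=1$ and a linear functional $\ell\le\mu$ with $\ell(u)=1$. The function $\kappa=\mu-\ell$ is convex and positively homogeneous, and $0\le\kappa\le2\mu$. The \emph{level} of a vertex $x$ is $\ell(x)$, and the level of an edge is that of its midpoint. The \emph{excess} of a path $\pi$ from $x$ to $y$ is
\[
X(\pi)=T(\pi)-\ell(y-x).
\]
It is additive, and a path that descends $s$ levels has excess at least $s$. Put $X(x,y)=X(\Gamma(x,y))$ and $g(v)=\E[X(0,v)_+]$. The function $g$ is subadditive on $\Z^d$ and $\kappa\le g\le C\mu$. Here and below, $c$ and $C$ are positive constants that depend only on $d,\psi,\ell$ and may change from line to line.

Let $\Gamma^t_n$ be the $T^t$-optimal path from $0$ to $\{\ell\ge n\}$ and let $Y^t_n=T^t(\Gamma_n^t)$. We omit $t$ when $t=0$.

\subsection{Inputs from the literature}
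We use the Harris inequality, the BK inequality \cite{BK85}, and the following facts.

\begin{enumerate}
\item[(I1)] \emph{Shape theorem} \cite{CD81,Boi90}. For stationary ergodic weights with all moments, and so for each $T^t$, a.s.\ $T^t(0,x)=\mu_t(x)+o(|x|)$. Hence $Y^t_n/n\to\lambda(t):=\min\{\mu_t(x):\ell(x)\ge1\}$ a.s.\ and in $L^1$. The function $\lambda$ is concave and $\lambda(0)=1$.
\item[(I2)] \emph{Lower large deviations} \cite{Kes86,Ahl15}. For $\e>0$ there are $c_\e,C_\e>0$ such that $\P(T(0,x)\le\mu(x)-\e s)\le C_\e e^{-c_\e s}$ for all $s\ge\mu(x)$.
\item[(I3)] Let $\tau_{\min}=\inf\psi$. There is $c_*>0$ such that for every $N\ge1$, with probability at least $1-e^{-N}$, every self-avoiding path of $N$ steps from $0$ has weight at least $(\tau_{\min}+c_*)N$. This is a Chernoff bound summed over $(2d)^N$ paths. In particular, $\P(|\Gamma^t_n|\ge N)\le Ce^{-cN}$ for $N\ge Cn$ and $n\ge1$.
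\item[(I4)] \emph{Lattice animals} \cite{Mar02}. If vertices are marked independently with probabilities at most $p$, the expected maximal number of marks on a self-avoiding path of $N$ steps from $0$ is at most $CNp^{1/d}$.
\item[(I5)] \emph{The Bou\'e--Dupuis formula} \cite{BD98}. For a Brownian motion $W$ in $\R^N$ and a bounded Borel function $\phi$,
\[
-\log\E e^{-\phi(W_1)}=\inf_\upsilon\E\Big[\phi\Big(W_1+\int_0^1\upsilon_s\,ds\Big)+\frac12\int_0^1|\upsilon_s|^2ds\Big],
\]
where $\upsilon$ ranges over progressively measurable drifts. We call $\E\int_0^1|\upsilon_s|^2ds$ the energy of $\upsilon$.
\end{enumerate}

\subsection{Extrapolating a deviation}
In this subsection $X$ is the least excess in a fixed family of self-avoiding paths between two given vertices.

\begin{lemma}\label{l:extra}
Let $z,z'\ge1$ and $\vartheta>0$. If $\P(X\ge a)\ge e^{-z^2}$ and $\P(X\le a')\ge e^{-z'^2}$, then
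\[
\P\big(X\le a'-\vartheta(a-a')+C\vartheta(1+\vartheta)(z+z')^2\big)\ge\exp\big(-C(z'+\vartheta(z+z'))^2\big).
\]
\end{lemma}

\begin{proof}
By (I3) the minimum is attained, so by approximation we may take the family finite. By \eqref{ass}, $X(\zeta)-C|\zeta|^2$ is a minimum of concave functions and is therefore concave. For $p''=p'+\vartheta(p'-p)$ this gives
\begin{equation}\label{e:semi}
X(p'')\le(1+\vartheta)X(p')-\vartheta X(p)+C\vartheta(1+\vartheta)|p'-p|^2 .
\end{equation}
Apply (I5) to $\phi=200z^2\mathbf 1\{X<a\}$. The left side is at most $z^2$. Hence there is a drift $\upsilon$ of energy at most $4z^2$ such that $p=W_1+\int\upsilon$ satisfies $X(p)\ge a$ with probability at least $0.99$. For the same $W$ we likewise find $\upsilon'$ of energy at most $4z'^2$ with $X(p')\le a'$ with probability at least $0.99$.

Let $\mathcal A$ be the event in the conclusion. By \eqref{e:semi} and Markov's inequality, $p''\in\mathcal A$ with probability at least $1/2$. The point $p''$ comes from the drift $\upsilon'+\vartheta(\upsilon'-\upsilon)$, whose energy is at most $y=4(z'+\vartheta(z+z'))^2$. Now (I5) with $\phi=-(y+2)\mathbf 1_{\mathcal A}$ gives $1+e^{y+2}\P(\mathcal A)\ge e$.
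\end{proof}

\begin{lemma}\label{l:tails}
There is a constant $Z_0$ with the following property. Suppose that $Z\ge Z_0$, $D\ge0$ and $\P(X\le-D)<e^{-Z^2}$. Let $\mathfrak m$ be a median of $X$ and $\sigma=C(\mathfrak m_++D+Z^2)/Z$. Then
\[
\P(X\ge\mathfrak m+\sigma z+Cz^2)\le e^{-z^2}\quad(z\ge1),\qquad \P(X\le\mathfrak m-\sigma z)\le e^{-z^2}\quad(1\le z\le cZ).
\]
\end{lemma}

\begin{proof}
If either bound fails, apply Lemma \ref{l:extra} to the offending event and the opposite median event, with $\vartheta=cZ/z$. For $c$ small and $C$ large it gives $\P(X\le-D)\ge e^{-Z^2}$.
\end{proof}

\section{Geometry at a controlled scale}\label{s:scales}

We first define the scales of interest. We then show, by one induction, that at such a scale there are many cheap connections and that a path of small excess cannot wander.

\subsection*{Choice of the parameters}
We use large integers $\Theta$, $\Lambda$ and $K$, chosen in this order, each large in terms of the previous ones. The value of $\Theta$ is fixed by Propositions \ref{p:bottle} and \ref{p:insert}. We put $Z=\Lambda\sqrt K$ and $\eta=10^{-3}$.
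\begin{center}\textbf{The constants $c$ and $C$ never depend on $\Theta$, $\Lambda$, $K$ or the scale.}\end{center}

\subsection{Controlled and regular scales}
Let $a(L)$ be the largest $A\ge0$ for which some $v\in\Z^d$ satisfies
\begin{equation}\label{e:marker}
\mu(v)\le L,\qquad \kappa(v)\le A,\qquad \P(X(0,v)\le-\Theta A)\ge e^{-Z^2}.
\end{equation}
This is a nondecreasing, right continuous step function that vanishes near $0$. We have $a(L)\le L$, and $a(L)=o(L)$ by (I2). Moreover
\begin{equation}\label{e:micro}
a(Z^2)\ge cZ^2/\Theta .
\end{equation}
Indeed, (I3) gives $\mu(u)\ge(\tau_{\min}+c_*)|u|_1$. Take $v$ nearest to $cZ^2u$, so that $\kappa(v)\le C$, and ask that all weights on one shortest lattice path to $v$ be below $\tau_{\min}+c_*/2$.

\begin{definition}
A pair $(L,A)$ is a \emph{controlled scale} if $L\ge KA>0$ and
\[
a(L')\le A\max\{(L'/L)^{1/K},\,L'/L\}\qquad\text{for all }L'>0.
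\]
It is a \emph{regular scale} if in addition $a(L)\ge A/4$.
\end{definition}

Fix a controlled scale. If $L<Z^2$ then $a(Z^2)\le Z^2/K$, contrary to \eqref{e:micro}. So $L\ge Z^2$, and since $Z^{2/K}\le2$, \eqref{e:micro} gives
\begin{equation}\label{e:Alarge}
AL^{-1/K}\ge cZ^2/\Theta .
\end{equation}
In particular $A\ge2d\log L$ and $L\ge cKZ^2/\Theta$.

We descend from $(L,A)$ along a ladder of scales. Two constants $C_0\ll C_1$, depending only on $d,\psi,\ell$, are chosen below. Until Proposition \ref{p:conn} is proved, $c$ and $C$ do not depend on them. Put $M=C_1^K$ and let $I\ge1$ be minimal with $LM^{-I}\le AC_1^{-I}$. Define
\[
A_i=AC_1^{i-I}\quad(0\le i\le I),\qquad L_i=LM^{i-I}\quad(1\le i\le I),\qquad L_0=A_0 .
\]
For $i\ge1$ we have $L_i>A_i$ and $a(\rho L_i)\le\rho A_i$ for all $\rho\ge1$. Also $L_1>A_1=AL^{-1/K}L_1^{1/K}$ forces $L_1>1$, so $A_1\ge cZ^2/\Theta$ by \eqref{e:Alarge}. In particular $A_0\ge\log M$. Let
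\[
\sB_i=\{v\in\R^d:\kappa(v)\le A_i,\ \mu(v)\le L_i\},\qquad \sD_i=\sB_i-\sB_i,
\]
and let $\|\cdot\|_i$ be the norm with unit ball $\sD_i$. The sets $\sB_i$ are convex, $\eta\sB_0\supset[-1,1]^d$, and
\[
C_1^{i-j}\sB_j\subset\sB_i\subset M^{i-j}\sB_j\quad(j<i),\qquad \frac{\mu(v)}{2L_i}\le\|v\|_i\le\frac{\kappa(v)}{A_i}+\frac{\mu(v)}{L_i}.
\]
Let $\mathcal N_i$ be a maximal $\frac12$-separated subset of $\Z^d$ for $\|\cdot\|_i$. Every translate of $\sD_i$ meets $\mathcal N_i$.

\begin{lemma}\label{l:max}
Let $i\ge1$ and $n,\rho\ge1$.
\begin{enumerate}
\item[(a)] For any family of at most $M^{4dn}$ pairs $(x,y)$ with $\mu(y-x)\le\rho L_i$ and $g(y-x)\le\rho A_i$, we have $\E\max X(x,y)_+\le3n\rho A_i$.
\item[(b)] If $\mu(v)\le21L_i$, then $\P(X(0,v)\le g(v)/2-2\eta A_i)\le\frac12M^{-4d}e^{-K}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu(v)\le\rho L_i$. By the definition of $a$, Lemma \ref{l:tails} applies to $X(0,v)$ with $D=\Theta(\rho A_i+g(v)+1)$. Since $\mathfrak m_+\le2g(v)$ and $Z^2\le C\Theta A_i$,
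\[
\sigma\le C\Theta(g(v)+\rho A_i)/Z .
\]
With $s=4dn\log M$, the expectation in (a) is at most $2\rho A_i+C\Theta\rho A_i\sqrt s/Z+Cs$. This proves (a) for large $\Lambda$. The upper tail bound and $\E X(0,v)\ge0$ give $\mathfrak m\ge g(v)-C\sigma$. So the lower tail bound with $z=cZ/\Theta$ bounds the probability in (b) by $e^{-c\Lambda^2K/\Theta^2}$, which suffices for large $\Lambda$.
\end{proof}

The statement to be proved by induction is the following.
\begin{itemize}
\item[$(\mathrm H_i)$] There is $\bc_i\in\R^d$ such that every lattice vector $v\in\bc_i+\sD_i$ has $g(v)\le C_0A_i$ and $\mu(v)\le C_0L_i$.
\end{itemize}
Clearly $(\mathrm H_0)$ holds with $\bc_0=0$. Rounding the points $jv/n$ to the lattice shows that $(\mathrm H_i)$ implies, for integers $n\ge1$,
\begin{equation}\label{e:sumset}
g(v)\le nC_0A_i,\quad\mu(v)\le nC_0L_i\qquad\text{for lattice }v\in n(\bc_i+\tfrac12\sD_i).
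\end{equation}

\subsection{Chaining and coarse graining}
In this subsection $i\ge1$, and we assume $(\mathrm H_j)$ for all $j<i$. Put $\bc^*=\sum_{j<i}\bc_j$.

\begin{lemma}\label{l:chain}
There are deterministic maps $x\mapsto x^\pm$ from $\Z^d\cap K\sD_i$ to $\Z^d$, each with at most $M^{2d}$ values, such that $x^+-x$ and $x-x^-$ lie in $\eta\sB_i\cap(\bc^*+2\sD_{i-1})$, and
\[
\E\max_xX(x,x^+)_+\le\eta A_i,\qquad\E\max_xX(x^-,x)_+\le\eta A_i .
\]
\end{lemma}

\begin{proof}
Put $x^{(-1)}=x$. For $0\le j<i$ choose $x^{(j)}\in\mathcal N_j\cap(x^{(j-1)}+\bc_j+\sD_j)$ as a function of $x^{(j-1)}$, and let $x^+=x^{(i-1)}$. The $j$th increment lies in $C_0\sB_j\subset C_0C_1^{j-i}\sB_i$, which gives the claim on $x^+-x$ for large $C_1$. Comparing volumes, $x^{(j)}$ takes at most $(CKM^{i-j})^d\le M^{2d(i-j)}$ values.

For $j\ge1$, Lemma \ref{l:max}(a) bounds $\E\max_xX(x^{(j-1)},x^{(j)})_+$ by $3(i-j)C_0A_j$. For $j=0$ use a fixed path of at most $CA_0$ edges. There are at most $(CKM^iA_0)^d$ starting points, so the exponential moment gives the bound $CiA_0$. The sum over $j$ is at most $CC_0A_i/C_1\le\eta A_i$. Finally put $x^-=-(-x)^+$ and use the symmetry $x\mapsto-x$ together with path reversal.
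\end{proof}

Call a path in $5\sD_i$ from $x$ to $y$ \emph{fast} if its excess is at most $g(y^+-x^-)/2-10\eta A_i$. With probability at least $1/2$, both maxima in Lemma \ref{l:chain} are at most $4\eta A_i$. This event and the existence of a fast path are both decreasing. Together they imply the event of Lemma \ref{l:max}(b) for one of at most $M^{4d}$ pairs. By the Harris inequality,
\begin{equation}\label{e:fast}
\P(\text{there is a fast path})\le e^{-K}.
\end{equation}

Cut a self-avoiding path $\pi$ into consecutive \emph{pieces} as follows. A piece that starts at $x$ ends at the first vertex $y$ such that $\|y-x\|_i\ge3$, or such that some subpath of the piece ending at $y$ has excess at most $-A_i$. The last piece may be incomplete. Let $N(\pi)$ be the number of pieces. Each piece stays within $\|\cdot\|_i$-distance $4$ of its start, and its subpaths have excess at least $-2A_i$. Consequently
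\begin{equation}\label{e:sub}
X(\pi')\ge-2A_iN(\pi)\qquad\text{for every subpath $\pi'$ of $\pi$.}
\end{equation}
To each piece attach a point of $\mathcal N_i$ nearest to its start. Call the piece \emph{bad} if, once this point is translated to the origin, the piece contains a fast path.

\begin{lemma}\label{l:pieces}
Let $r\ge1$. With probability at least $1-2e^{-Kr/200}$, every self-avoiding path $\pi$ that starts in $\sD_i$ and has $N(\pi)\ge r$ has at most $N(\pi)/100$ bad pieces and satisfies
\begin{equation}\label{e:pieces}
1.8\,N(\pi)\le4X(\pi)/A_i+\ell(\Delta\pi)/L_i+18,
\end{equation}
where $\Delta\pi$ is its displacement.
\end{lemma}

\begin{proof}
For a path with $N$ pieces there are at most $C^N$ choices of the attached points and of the set of bad pieces. The pieces are edge disjoint. By \eqref{e:fast} and the BK inequality, the probability that some such path has more than $N/100$ bad pieces is at most $C^Ne^{-KN/100}\le e^{-KN/200}$. Sum this over $N\ge r$.

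Give a piece with excess $X$ and displacement $v$ the \emph{score} $4X/A_i+\ell(v)/L_i$. Every score is at least $-16$. A complete piece that is not bad has $\|v\|_i\ge3$. With $v'=y^+-x^-$, its score is at least
\[
\frac{2\kappa(v')}{A_i}+\frac{\ell(v')}{L_i}-42\eta\ge\frac{\kappa(v')}{A_i}+\frac{\mu(v')}{L_i}-42\eta\ge\|v\|_i-44\eta\ge2 .
\]
Summing the scores gives \eqref{e:pieces}.
\end{proof}

\subsection{Cheap connections}

\begin{proposition}\label{p:conn}
$(\mathrm H_i)$ holds for all $i\le I$.
\end{proposition}

\begin{proof}
Assume $(\mathrm H_j)$ for $j<i$. We find $d$ pieces of geodesics with independent displacements and add up their initial segments.

\textbf{Step 1:} Let $\varphi$ be a linear functional with $\sup_{\sD_i}|\varphi|=1$, and pick $v\in\sB_i$ with $|\varphi(v)|\ge1/2$. Consider the geodesic from $0$ to a lattice point nearest $nv$. By (I1) its total score is at most $5n+o(n)$. By Lemma \ref{l:pieces}, a.s.\ for large $n$ it has at most $3n$ pieces, of which at most $0.03n$ are bad. Since scores are at least $-16$, at most $0.02n$ pieces have excess above $1000A_i$. Each piece contributes at most $4$ to $|\varphi|$. So one of the other pieces has a displacement $w$ with $|\varphi(w)|\ge1/12$.

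Fix such a piece, as a deterministic lattice path. It is not bad, so its initial segments have excess at most $(1000+10\eta)A_i$. Hence for the displacement $p$ of any initial segment, including the empty one, there is a lattice vector $p'$ with
\begin{equation}\label{e:prefix}
p'\in p+2\bc^*+4\sD_{i-1},\qquad g(p')\le2001A_i,\qquad\mu(p')\le9L_i .
\end{equation}

\textbf{Step 2:} Choose $d$ such pieces, with displacements $w_1,\dots,w_d$, each time using a functional that vanishes on the earlier displacements. By triangularity, the coordinates of any $y$ in this basis are at most $49^d\|y\|_i$ in absolute value. Repeat the $k$th piece periodically to get a continuous curve $\gamma_k:[0,\infty)\to\R^d$ with $\|\gamma_k(s)-sw_k\|_i\le8$. Let $R=49^d(8d+1)$ and $\bc'=R\sum_kw_k$. For $y\in\bc'+\sD_i$, consider the map that sends $(s_k)$ to the coordinates of
\[
y-\sum_k(\gamma_k(s_k)-s_kw_k).
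\]
It maps $[0,2R]^d$ continuously to itself. At a Brouwer fixed point, $y=\sum_k\gamma_k(s_k)$. Thus, up to $d$ lattice steps, $y$ is a sum of exactly $n_0=d(2R+1)$ displacements of initial segments. By \eqref{e:prefix} there is a lattice vector
\[
y'\in y+2n_0\bc^*+5n_0\sD_{i-1}\quad\text{with}\quad g(y')\le2001n_0A_i,\quad\mu(y')\le9n_0L_i .
\]

\textbf{Step 3:} Put $\bc_i=\bc'+2n_0\bc^*+10n_0\bc_{i-1}$. Given a lattice vector $v\in\bc_i+\sD_i$, apply Step 2 to $y=v-\bc_i+\bc'$. Then $v-y'\in10n_0(\bc_{i-1}+\frac12\sD_{i-1})$. If $C_1\ge10n_0C_0$, then \eqref{e:sumset} gives $g(v-y')\le A_i$ and $\mu(v-y')\le L_i$. So $(\mathrm H_i)$ holds provided $C_0\ge2001n_0+1$.
\end{proof}

From now on we use only the top of the ladder and drop the index $I$. Let $w$ be a lattice point nearest $8\bc$ and put $H=\ell(w)$. By \eqref{e:sumset},
\begin{equation}\label{e:w}
g(v)\le CnA,\quad\mu(v)\le CnL\qquad\text{for lattice }v\in nw+3n\sD,\ n\ge1 .
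\end{equation}
Apply this to a lattice point nearest $w-2Lu$, and use $-\ell\le\kappa\le g$ and $L\ge KA$. It follows that $L\le H\le CL$.

\begin{lemma}\label{l:plane}
For $n\ge1$ we have $\E|Y_n-n|\le CA(1+n/L)$.
\end{lemma}

\begin{proof}
Let $\pi=\Gamma(0,jw)$ with $j=\lceil n/H\rceil$. By \eqref{e:w} and Lemma \ref{l:pieces}, $\E N(\pi)\le Cj$. Stopping $\pi$ at level $n$ and using \eqref{e:sub} gives $Y_n-n\le X(\pi)+2AN(\pi)+C$. This bounds $\E(Y_n-n)_+$. Lemma \ref{l:pieces} then gives $\E N(\Gamma_n)\le C(1+n/L)$, and $Y_n-n\ge-2AN(\Gamma_n)$.
\end{proof}

\section{Construction of a bottleneck}\label{s:bottle}

In this section and the next, $(L,A)$ is a regular scale. Put
\[
r=1600\Lambda^2,\qquad m=200r,\qquad q=3mZ^2,\qquad G=\Theta mA/80 .
\]
Take $v\in\sB$ satisfying \eqref{e:marker} with the value $a(L)$. By Lemma \ref{l:pieces}, applied with $r/4$,
\begin{equation}\label{e:gain}
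\P(\text{some path in $r\sD$ from $0$ to $v$ has excess at most }-\Theta A/4)\ge e^{-Z^2}-2e^{-2Z^2}\ge e^{-2Z^2}.
\end{equation}
We string $m$ of these events together. Let $x_j=jw$, $\xin=x_{-10m}$ and $\xout=x_{11m}$. The \emph{tube} is $\bigcup_{0\le j<m}(x_j+r\sD)$, and a tube edge is an edge with both ends in it. Tube vertices have levels in $[-0.01mH,1.01mH]$. A tube vertex is \emph{early} if its level is at most $0.2mH$, and \emph{late} if its level is at least $0.8mH$.

\subsection{Connections in the slab}
Consider
\[
\sum_{j=-10m}^{11m-1}X(x_j,x_{j+1})_++\sum_{j=0}^{m-1}X(x_j+v,x_{j+1})_++\max X(x_{j-r},z)_++\max X(z,x_{j+r})_+ ,
\]
where the maxima are over $0\le j<m$ and $z\in x_j+r\sD$. Its mean is at most $CmA$. For the sums this is \eqref{e:w}. For the maxima, pass through $z^-$ or $z^+$ and use Lemma \ref{l:chain}, \eqref{e:w} and Lemma \ref{l:max}(a). So with probability at least $1-10^{-4}$ the expression is at most $CmA$.

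Apply Lemma \ref{l:pieces} with $m$ in place of $r$ in the $(Cm)^d$ translates of $\sD$ needed to cover all the starting points. Outside a further event of probability $10^{-4}$, each geodesic in the expression has at most $Cm$ pieces. By \eqref{e:sub} it then goes at most $CmA$ levels below its start or above its end. Hence we may fix
\[
b=CmA,\qquad\sS=\{x:\ell(\xin)-b\le\ell(x)\le\ell(\xout)+b\}
\]
so that the following decreasing event has probability at least $1-2\cdot10^{-4}$:
\[
\mathsf{Conn}=\{\text{the expression above, computed with paths in $\sS$, is at most }b\}.
\]
Write $T^\sS$ and $X^\sS$ for optimal values over paths in $\sS$. On $\mathsf{Conn}$, for every tube vertex $z$,
\begin{equation}\label{e:conn}
X^\sS(\xin,z),\ X^\sS(z,\xout),\ X^\sS(\xin,\xout)\le b .
\end{equation}
By Lemma \ref{l:pieces} and \eqref{e:sub}, $\P(X^\sS(\xin,\xout)\le-Cb)<e^{-Z_0^2}$. So Lemma \ref{l:tails} gives
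\begin{equation}\label{e:ui}
\E X^\sS(\xin,\xout)_+\le Cb .
\end{equation}
Note that $G/b$ is a constant multiple of $\Theta$, and that $b\le CmH/K$.

\subsection{The planted environment}
Let $P$ be the optimal path in $\sS$ from $\xin$ to $\xout$. Its \emph{core} is its part between its first vertex of level at least $0.3mH$ and its first vertex of level at least $0.7mH$. Let $\mathsf{Bot}$ be the event that $X(P)\le-G$ and that every tube vertex $z$ on $P$ satisfies
\[
X(P[\xin,z])\le\begin{cases}b&z\text{ early},\\-G&\text{otherwise},\end{cases}\qquad
X(P[z,\xout])\le\begin{cases}b&z\text{ late},\\-G&\text{otherwise}.\end{cases}
\]
This event is determined by $P$ and the weights on $P$.

\begin{proposition}\label{p:bottle}
There is a pair of random environments $(\xi,\widetilde\xi)$ with the following properties.
\begin{enumerate}
\item[(i)] $\widetilde\xi$ has law $\P$, and the law of $\xi$ is at most $e^q\P$.
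\item[(ii)] $\xi\in\mathsf{Bot}$ with probability at least $0.999$.
\item[(iii)] $\widetilde\xi=\xi$ off the tube edges, and $\widetilde\xi\le\xi$ on every tube edge outside $P(\xi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\mathsf{Conn}$ and the translates of \eqref{e:gain} by $x_0,\dots,x_{m-1}$ all occur. If $z\in x_j+r\sD$ is not early then $j-r\ge m/10$, so $X^\sS(\xin,z)\le b-\Theta mA/40\le-G$ for large $\Theta$. The other requirements are checked in the same way, so $\mathsf{Bot}$ occurs.

Sample the weights off the tube edges from $\P$. With probability at least $0.999$, the conditional probability of $\mathsf{Conn}$ is at least $1/2$. If it is not, let $\xi=\widetilde\xi$ have i.i.d.\ tube weights. If it is, the Harris inequality shows that $\mathsf{Bot}$ has conditional probability at least $\frac12e^{-2mZ^2}\ge e^{-q}$, and we sample the tube weights of $\xi$ conditionally on $\mathsf{Bot}$.

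In the latter case, condition further on $P$ and its weights. The other tube weights are then i.i.d.\ conditioned on the increasing event that $P$ is optimal. By the Harris inequality they dominate i.i.d.\ weights. Define $\widetilde\xi$ on these edges by a monotone coupling, and by fresh samples on the tube edges of $P$.
\end{proof}

We also need a crude lower bound. Let $\mathsf{Low}_\e$ be the event that
\[
T^\sS(x,y)\ge(1-\e)\mu(y-x)-\e mH\qquad\text{for all }x,y\in\sS\text{ with }\mu(x)\le(mH)^2 .
\]
By (I2), it fails for $\xi$ with probability at most $C_\e e^{q-c_\e mH}$. Write $\mathsf{Low}$ for the case $\e=10^{-4}$. Since $H\ge cKZ^2/\Theta$, we have $\xi\in\mathsf{Low}$ with probability at least $0.999$. On $\mathsf{Bot}\cap\mathsf{Low}$, applying the lower bound on both sides of a vertex $x\in P$ gives $|X(P[\xin,x])|\le mH/100$. Therefore:
\begin{enumerate}
\item[(B1)] The core comes after all early vertices of $P$ and before all late ones. Its weight lies in $[0.35mH,mH]$ and its levels lie in $[0,mH]$.
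\item[(B2)] The part of $P$ between two tube vertices has weight at most $2mH$. A path from a tube vertex accumulates weight at least $9mH$ before it can leave $\sS$.
\end{enumerate}

\section{Inserting bottlenecks along a geodesic}\label{s:insert}

We now insert three copies of $\sS$ into the path of a long geodesic. After describing the operation, we show that an i.i.d.\ insertion saves little, and deduce that a planted insertion captures the geodesic. A local observable is fixed. We assume $|t|\le t_0$, where $t_0\in(0,A/L)$ is small in terms of the observable, the parameters and the scale, but does not depend on $n$.

\subsection{The insertion}
Let $\be$ be a unit lattice vector that maximizes $\ell$. Put $R_0=\lceil b/\ell(\be)\rceil+10d$ and
\[
V_1=\xout-\xin+2R_0\be,\qquad V=3V_1,\qquad h=\ell(V)\in[63mH,70mH].
\]
Call $n\ge4h$ \emph{admissible} for $t$ if
\begin{equation}\label{e:adm}
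\E Y^t_{n+h}\ge\E Y^t_n+h-A .
\end{equation}
Fix such an $n$. Let $k$ be independent of $\omega$ and uniform on a subinterval of $[h,n-h]$ of length at least $n/4$. Write $\Gamma=\Gamma^t_n(\omega)$. A \emph{switch} is a vertex at which $\Gamma$ passes from an edge of level at most $k$ to an edge of level above $k$, or the reverse. Its level is within $\ell(\be)/2$ of $k$. Let $y$ and $y'$ be the first and the last switch, and let $N_k$ be the number of switches.

Keep the weights of the edges of level at most $k$, and translate all the other weights by $V$. The edges with level in $(k,k+h]$ are \emph{new}. Among them lie three disjoint translates $\sS_0,\sS_1,\sS_2$ of $\sS$, where $\sS_j$ has its copy of $\xin$ at $y+jV_1+R_0\be$. Take independent copies $(\xi_j,\widetilde\xi_j)$ of the pair in Proposition \ref{p:bottle}, independent of $(\omega,k)$, and fill the three slabs as follows:
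\[
\widetilde\omega:\ (\widetilde\xi_0,\widetilde\xi_1,\widetilde\xi_2),\qquad
\omega^0:\ (\xi_0,\widetilde\xi_1,\xi_2),\qquad
\omega^1:\ (\xi_0,\xi_1,\xi_2).
\]
The remaining new edges get fresh weights, common to the three environments. Conditioning on $\omega$ shows that
\begin{equation}\label{e:density}
\text{given $k$, $\widetilde\omega$ has law $\P$, and the laws of $\omega^0,\omega^1$ are at most $e^{3q}\P$.}
\end{equation}

We join $y$ to $y'+V$ through the three slabs by \emph{links}. Straight links in direction $\be$ run from $y$ to the first copy of $\xin$, and from each copy of $\xout$ to the next copy of $\xin$. The last link goes from $y+V-R_0\be$ to $y'+V-R_0\be$, staying next to the straight segment, and then to $y'+V$. The links use at most $C(b+|y-y'|)$ edges. All of them are new, and none is a tube edge.

\subsection{An i.i.d.\ slab saves little}
A \emph{loop} is a subpath of $\Gamma$ with more than $C_2A$ steps whose endpoints differ in level by at most $\ell(\be)$. Here $C_2$ is a large constant. Let $U$ be the number of vertices of $\Gamma$ that lie on a loop.

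\begin{lemma}\label{l:loops}
$\E U\le CAn/L$.
\end{lemma}

\begin{proof}
Choose edge disjoint loops with $U'\ge U/3$ steps in total. There are at most $U'/(C_2A)$ of them. Cut the rest of $\Gamma$ at the ends of its pieces. Each resulting part has excess at least $-2A$, so the chosen loops have total excess at most
\[
X(\Gamma)+2A(N(\Gamma)+1)+2U'/C_2 .
\]
Call a vertex \emph{cheap} if it starts a self-avoiding path of $\lceil A\rceil$ steps with weight less than $c_*\lceil A\rceil$. Let $Q$ be the number of cheap vertices on $\Gamma$. Splitting the loops into runs of $\lceil A\rceil$ steps shows that their total excess is at least $c_*U'-CU'/C_2-CAQ$. For large $C_2$ we get
\[
U\le C\big(X(\Gamma)_++AN(\Gamma)+AQ\big).
\]
Since $T(\Gamma)\le(1+4|t|)Y_n$, Lemma \ref{l:plane} gives $\E X(\Gamma)_+\le CAn/L$. Lemma \ref{l:pieces} then gives $\E N(\Gamma)\le Cn/L$. By (I3) a vertex is cheap with probability at most $e^{-A}$, and $\Z^d$ splits into $CA^d$ classes within which these events are independent. So (I3), (I4) and $A\ge2d\log L$ give $\E Q\le CA^de^{-A/d}n+C\le Cn/L$.
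\end{proof}

Let $\mathsf{Loop}$ be the event that $\Gamma[y,y']$ is a loop. On it, every switch lies on a loop. A given vertex is a switch only for $k$ in an interval of bounded length. Hence
\begin{equation}\label{e:switch}
\P(\mathsf{Loop})\le\E[N_k;\mathsf{Loop}]\le CA/L\le C/K .
\end{equation}

\begin{lemma}\label{l:fresh}
Let $\Delta=Y^t_{n+h}(\widetilde\omega)-Y^t_n(\omega)-h$. Then $\E|\Delta|\le Cb$.
\end{lemma}

\begin{proof}
By \eqref{e:adm} and \eqref{e:density}, $\E\Delta\ge-A$. So it suffices to bound $\E\Delta_+$, which we do by exhibiting paths.

Off $\mathsf{Loop}$, follow $\Gamma$ to $y$, then the links and the optimal crossings of the three slabs, and then the translate of the part of $\Gamma$ after $y'$. By \eqref{e:ui}, the positive part of the excess of the middle portion has mean at most $Cb$.

On $\mathsf{Loop}$, follow all of $\Gamma$, translating the edges above level $k$. At each switch $x$, insert a fixed path of at most $Ch$ new edges between $x$ and $x+V$. By \eqref{e:switch} the mean added weight is at most $ChA/L\le Cb$.

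When $t\ne0$ there are two corrections. The new edges contribute at most $|t|$ times their weight. Also, $f_e$ may change on edges of $\Gamma$ within a bounded distance of level $k$, and the mean weight of these edges is bounded uniformly in $n$. Both corrections are negligible for small $t_0$.
\end{proof}

\subsection{A planted slab captures the geodesic}
For $i=0,1$ let $\gamma^i=\Gamma^t_{n+h}(\omega^i)$. Let $P_j\subset\sS_j$ be the translate of $P(\xi_j)$, and let $z_j$ be the first vertex of its core.

\begin{proposition}\label{p:insert}
With probability at least $0.9$, all $\xi_j$ lie in $\mathsf{Bot}\cap\mathsf{Low}$, and both $\gamma^0$ and $\gamma^1$ traverse the core of $P_0$ and later the core of $P_2$. If $t=0$, then on the same event
\begin{equation}\label{e:step}
X(\gamma^i)\le Y_n(\omega)-n+Cb,\qquad T(\gamma^0[z_0,z_2])-T(\gamma^1[z_0,z_2])\ge G/2,
\end{equation}
where $\gamma^i$ is measured in $\omega^i$.
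\end{proposition}

\begin{proof}
Each of the following holds with probability at least $0.99$.
\begin{enumerate}
\item All $\widetilde\xi_j$ lie in $\mathsf{Conn}$ and all $\xi_j$ lie in $\mathsf{Bot}\cap\mathsf{Low}$.
\item $\Delta\ge-Cb$, and the links have total weight at most $Cb$. This uses Lemma \ref{l:fresh} and \eqref{e:switch}.
\item For each $j$ and all $z,z'\in P_j$, every other self-avoiding path in $\sS_j$ between $z$ and $z'$ has $\xi_j$-weight greater than $(1+4t_0)T(P_j[z,z'])$. This holds for small $t_0$, because there are no ties and only finitely many such paths have weight below any given bound.
\item The edges of $\Gamma,\gamma^0,\gamma^1$ that are new, or on which $f_e$ can be affected by the insertion, have total weight at most $1/t_0$. Indeed, averaging over $k$ and using \eqref{e:density} bounds the mean of this weight uniformly in $n$ and $t$.
\end{enumerate}
Assume all four. By (4), the terms $tF$ cause only a bounded error in each comparison below.

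Fix $i$. The \emph{planted paths} are $P_0,P_2$ and, if $i=1$, also $P_1$. Their tube vertices are \emph{marked}. Between the first and the last marked vertex of $P_j$ that it visits, $\gamma^i$ follows $P_j$: it cannot leave $\sS_j$ by (B2), and then (3) applies.

Consider a \emph{free stretch} $\pi$ of $\gamma^i$. By this we mean a subpath with no marked vertex in its interior, which starts at $0$ or at a marked vertex, and ends at a marked vertex of a later slab or at the end of $\gamma^i$. Let $p$ and $p'$ be its endpoints. Write $X^t=X+tF$. Let $X^\circ(\pi)$ be $X^t(\pi)$, reduced by $X^t(\Gamma[0,y])$ if $p=0$, and by the $X^t$-value of the part of $\Gamma$ after $y'$ if $p'$ is the end. We claim that
\begin{equation}\label{e:free}
X^\circ(\pi)\ge-Cb .
\end{equation}
The stretch uses no tube edge of a planted path, so its weights do not increase when $\omega^i$ is replaced by $\widetilde\omega$. Complete it in $\widetilde\omega$ to a path from $0$ to level $n+h$, using as needed the two outer parts of $\Gamma$, the links and \eqref{e:conn}. This gives $\Delta\le X^\circ(\pi)+Cb$, and \eqref{e:free} follows from (2).

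Next, let $\Pi^i$ be the path in $\omega^i$ made of the two outer parts of $\Gamma$, the links, and the optimal crossings of the three slabs. It contains the planted paths. Since $\pi$ is optimal, it costs no more than the corresponding part of $\Pi^i$. By $\mathsf{Bot}$, this gives $X^\circ(\pi)\le Cb-G$ in each of three cases:
\begin{itemize}
\item $p$ is marked and not late;
\item $p'$ is marked and not early;
\item a whole planted path lies between $p$ and $p'$ on $\Pi^i$.
\end{itemize}
We fix $\Theta$ so large that $G$ exceeds four times each multiple of $b$ appearing here. All three cases then contradict \eqref{e:free}. So the first marked vertex of $\gamma^i$ is an early vertex of $P_0$, its last marked vertex on $P_0$ is late, the next marked vertex is an early vertex of the next planted path, and so on. By (B1), $\gamma^i$ traverses the cores.

Now let $t=0$. The first bound in \eqref{e:step} comes from comparing $\gamma^i$ with $\Pi^i$. For the second, take the free stretch of $\gamma^0$ from $P_0$ to $P_2$. Its excess is at least $-Cb$, while in $\omega^1$ its endpoints are joined along $\Pi^1$ with excess at most $Cb-G$. The rest of $\gamma^0[z_0,z_2]$ lies on $P_0$ and $P_2$ and has the same weight in both environments.
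\end{proof}

\section{Regular scales are unbounded}\label{s:large}

So far we have not shown that any regular scale exists. The aim of this section is the following.

\begin{proposition}\label{p:large}
If $K$ is large enough, there are regular scales $(L,A)$ with $L$ arbitrarily large.
\end{proposition}

We begin with a lemma about bounded functions. Divide an interval into four equal closed children, and repeat this for $J$ generations. Given a function $S$ on the interval and $x>0$, call an interval of this tree \emph{split} if the supremum of $S$ over one of its children is at least $x$ below the supremum over the interval.

\begin{lemma}\label{l:tree}
Suppose that $\sup S-\inf S\le D$. A uniformly chosen interval of generation $J$ has at least $J/8$ split ancestors with probability at most $2^{D/x}e^{-J/60}$.
\end{lemma}

\begin{proof}
Descend the tree at random. The supremum never increases, so it drops by at least $x$ at most $D/x$ times. From a split interval it does so with probability at least $1/4$. Hence $2^{-\#\text{drops}}(8/7)^{\#\text{splits}}$ is a supermartingale. Apply Markov's inequality and $(7/8)^{1/8}\le e^{-1/60}$.
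\end{proof}

\begin{lemma}\label{l:poly}
If $K$ is large enough, then $\sup_La(L)L^{-1/K}=\infty$.
\end{lemma}

\begin{proof}
Suppose that the supremum $s$ is finite. It is positive by \eqref{e:micro}. Choose $L_*$ with $a(L_*)\ge sL_*^{1/K}/2$, and put $L=4KL_*$ and $A=sL^{1/K}$. Then $A\le4a(L_*)\le L/K$, so $(L,A)$ is regular. Moreover $(L',sL'^{1/K})$ is controlled for every $L'\ge L$. In this proof $C'$ denotes constants that may depend on $\Theta$ and $\Lambda$, but not on $K$.

\textbf{Step 1: the insertion.} Put $J=300q$, $n_0=2\cdot4^Jh$, $L'=3n_0$ and $A'=sL'^{1/K}$. Since $J\le C'K$, we have $A'\le C'A$. Lemma \ref{l:plane} at the scale $(L',A')$ gives $\E Y_{2n_0}-\E Y_{n_0}\ge n_0-C'A$. For large $K$, some multiple $n$ of $h$ in $[n_0,2n_0]$ is therefore admissible for $t=0$. Carry out the insertion at the scale $(L,A)$ with $k=k_0+jh$, where $k_0$ is uniform on $[h,2h]$ and $j$ is independent and uniform on $\{0,\dots,4^J-1\}$.

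\textbf{Step 2: the two geodesics differ by a step.} Apply Lemma \ref{l:pieces} at the scale $(L',A')$, with the threshold $800q/K\le C'$ for the number of pieces. By \eqref{e:density}, it fails for $\omega^i$ with probability at most $2e^{-q}$. Combine this with Proposition \ref{p:insert}, Lemma \ref{l:plane} and \eqref{e:sub}. With probability at least $0.85$, the conclusions of Proposition \ref{p:insert} hold and every subpath of $\gamma^0$ or $\gamma^1$ has excess in $[-C'A,C'A]$.

On this event neither geodesic ever descends more than $C'A$ levels, which is less than $H$ for large $K$. So the parts of $\gamma^i$ before $z_0$ and after $z_2$ avoid $\sS_1$. The two environments agree outside $\sS_1$, so by uniqueness of geodesics these parts are the same for $i=0$ and $i=1$.

For $0\le x\le n+h$, let $S(x)+x$ be the weight of $\Gamma_{n+h}$ up to its first vertex of level at least $x$. The function $S$ depends only on the environment. Write $S^i$ for its value in $\omega^i$. On our event $|S^i|\le C'A$, and by \eqref{e:step},
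\[
S^0=S^1\text{ on }[0,k],\qquad S^0\ge S^1+G/2\text{ on }[k+h,n+h].
\]

\textbf{Step 3: the step reveals the position.} Use the tree on $[k_0,k_0+4^Jh]$ with $x=G/4$. Then $[k,k+h]$ is a uniformly chosen interval of generation $J$. Suppose that it lies in the second or third child of some ancestor. The supremum over the fourth child minus the supremum over the first is at least $G/2$ larger for $S^0$ than for $S^1$. So this ancestor is split for $S^0$ or for $S^1$. The number of such ancestors is binomial with parameters $J$ and $1/2$, and is at least $J/4$ with probability at least $0.95$.

Hence for one value of $i$, with probability at least $0.4$, we have $|S^i|\le C'A$ and $[k,k+h]$ has at least $J/8$ split ancestors for $S^i$. By \eqref{e:density}, this probability is at most $e^{3q}$ times the corresponding probability for an i.i.d.\ environment independent of $k$. Lemma \ref{l:tree} now gives
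\[
0.4\le e^{3q}\,2^{C'}e^{-J/60}=2^{C'}e^{-2q}.
\]
Since $q\ge K$, this is false for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:large}]
By Lemma \ref{l:poly} there are arbitrarily large $L_*$ such that $a(L')\le a(L_*)(L'/L_*)^{1/K}$ for all $L'\le L_*$. Since $a(L')=o(L')$, the ratio $a(L')/L'$ attains its maximum over $[L_*,\infty)$ at some $L$. Put $A=a(L)$. Then $a(L')\le AL'/L$ for $L'\ge L_*$. For $L'\le L_*$,
\[
a(L')\le A(L_*/L)(L'/L_*)^{1/K}\le A(L'/L)^{1/K}.
\]
Finally, $L\ge KA$ when $L_*$ is large.
\end{proof}

\begin{center}\textbf{We now fix $K$. In particular $q$ is the same at all regular scales.}\end{center}

\section{Differentiability and the proofs of the main theorems}\label{s:final}

\subsection{Proof of Theorem \ref{main3}}
We need a standard coarse graining estimate, which says that no path can beat the time constant on a positive fraction of the levels.

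\begin{lemma}\label{l:bands}
Fix $s\in(0,1/2]$ and $\e,C_3>0$. There is $R$ such that the following holds with probability tending to one as $n\to\infty$. For every path from $0$ to level $n$ with at most $C_3n$ steps, and all but $\e n/R$ of the integers $j\in[0,n/R-1]$, the path has a subpath with levels in $(jR,(j+1)R)$ and $T^s$-weight at least $(\lambda(s)-\e)R$.
\end{lemma}

\begin{proof}
Shrink each band $\{jR<\ell<(j+1)R\}$ by a bounded amount on both sides, so that the $T^s$-weights in different bands are independent. Tile $\R^d$ by cubes of side $\delta R$. Call a cube $j$-bad if it contains the start of an upward crossing of band $j$, inside that band, with $T^s$-weight below $(\lambda(s)-\e)R$. Take $\delta$ small and apply (I1) from a lattice point of the cube. The probability $p_R$ of being $j$-bad then tends to $0$ as $R\to\infty$, uniformly in the cube and in $j$.

From the path extract its first crossing of each band. These crossings occur in order, so there are at most $e^{C_4n/R}$ possible sequences of starting cubes, where $C_4$ does not depend on $R$. The probability that one of these sequences has $\e n/R$ bad cubes is at most $(2e^{C_4}p_R^\e)^{n/R}$.
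\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By homogeneity we may take $x=u$. The concave function $\mu_t(u)$ is at least $\lambda(t)$, with equality at $t=0$. It is therefore enough to show that $\lambda$ is differentiable at $0$.

Suppose that $\alpha:=\lambda'(0+)<\lambda'(0-)$, and let $\beta$ be the average of the two derivatives. At each regular scale, the core of $P(\xi)$ satisfies one of $F\ge\beta T$ and $F\le\beta T$ with probability at least $1/2$. By Proposition \ref{p:large}, after replacing $f$ by $-f$ if necessary, we may assume that the first holds at arbitrarily large regular scales.

Fix $s$ and $\e$ small, and take $R$ from Lemma \ref{l:bands}, with $C_3$ supplied by (I3). Choose one of these regular scales, so large that $h\ge R/\e$, that $H$ exceeds the range of $f$ in levels, and that $\xi\in\mathsf{Low}_\e$ with probability at least $0.9$. Then fix $0<t<\min\{s,t_0,A/h\}$. Since $\lambda(t)\ge1-t>1-A/h$, there are arbitrarily large admissible $n$. We let $n\to\infty$ along them and write $\gamma=\Gamma^t_{n+h}(\omega)$.

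\textbf{Step 1: a positive density of cores.} Call $k$ \emph{rich} if $\gamma$ has a subpath $\pi$ with levels in $(k,k+h)$ such that
\[
h/200\le T(\pi)\le h,\qquad\max_\pi\ell-\min_\pi\ell\le T(\pi)+\e h,\qquad F(\pi)\ge\beta T(\pi).
\]
Take $k$ uniform on $[h,n-h]$. By Proposition \ref{p:insert} and (B1), $k$ is rich in $\omega^1$ with probability at least $0.3$, as witnessed by the core of $P_0$. By \eqref{e:density}, it is rich in $\omega$ with probability at least $0.3e^{-3q}$. Take a largest $h$-separated set of rich levels, with one witness for each, and let $\Sigma$ be the total $T$-weight of the witnesses. Then $\Sigma\le n$, and for large $n$,
\[
\E\Sigma\ge c_3n,\qquad\text{where }c_3=e^{-3q}/2000 .
\]
The constant $c_3$ does not depend on $s,\e,t$ or the scale.

\textbf{Step 2: a lower bound on $T^s(\gamma)$.} There are at most $n/h$ witnesses. The bands of Lemma \ref{l:bands} that meet one of them therefore have total width at most $\Sigma+3\e n$. Apply the lemma to the other bands. With probability tending to one,
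\[
T^s(\gamma)\ge(1+s\beta)\Sigma+\lambda(s)(n-\Sigma)-C\e n\ge\lambda(s)n+s(\beta-\alpha)\Sigma-C\e n,
\]
where we used $\lambda(s)\le1+s\alpha$.

\textbf{Step 3: an upper bound on $T^s(\gamma)$.} We have $\E T^t(\gamma)\le(1+t\alpha)n+o(n)$ and $\E T(\gamma)\ge n-o(n)$. Hence $\E F(\gamma)\le\alpha n+o(n)$, and so
\[
\E T^s(\gamma)=\E T^t(\gamma)+(s-t)\E F(\gamma)\le(1+s\alpha)n+o(n).
\]

Compare the two bounds and let $\e\to0$. We obtain $\lambda(s)\le1+s\alpha-c_3s(\beta-\alpha)$ for all small $s>0$. This contradicts $\lambda'(0+)=\alpha$.
\end{proof}

\subsection{Tightness and the proofs of Theorems \ref{main1} and \ref{main2}}
Let $f$ be a local observable. Almost surely (I1) holds for all rational $t\in[-1/2,1/2]$. On this event, if $x_n$ has direction $u$, then
\[
T(0,x_n)+tF(\Gamma(0,x_n))\ge(\mu_t(u)-o(1))|x_n|,\qquad T(0,x_n)=(\mu(u)+o(1))|x_n| .
\]
Let $t\to0$ from both sides. By Theorem \ref{main3},
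\begin{equation}\label{e:Fconv}
F(\Gamma(0,x_n))/|x_n|\to\partial_t\mu_t(u)|_{t=0},
\end{equation}
simultaneously for all $u$ and all such sequences.

Two simple bounds remove the factor $\tau_e$ in $F$ and give tightness. First, by (I1) and (I3), a.s.\ $|\Gamma(0,x)|\le C|x|$ for all large $x$. Second, let $\mathcal A$ be an event of probability $p$ that depends on the weights within distance $\rho$ of the origin. The probability that some self-avoiding path of $N$ steps from $0$ has at least $\delta N$ vertices $z$ with $\theta_z\omega\in\mathcal A$ is at most $2(4d)^Np^{c(\rho)\delta N}$. So if $p$ is small in terms of $\delta$ and $\rho$, then
\begin{equation}\label{e:rare}
\limsup_{|x|\to\infty}\Env_x(\mathcal A)\le\delta\qquad\text{a.s.}
\end{equation}
Taking $\mathcal A=\{\tau_e\notin[1/B,B]\}$ for each edge $e$ shows that the family $(\Env_x)$ is a.s.\ tight.

Now let $\varphi$ be a continuous function of finitely many weights with $|\varphi|\le1$. For $\delta>0$ and $e=\{z,z'\}$ put
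\[
f_e=\frac{\delta\,(\varphi(\theta_z\omega)+\varphi(\theta_{z'}\omega))}{2\max(\tau_e,\delta)} .
\]
This is a local observable, and every self-avoiding path $\pi$ satisfies
\[
\Big|\delta^{-1}F(\pi)-\sum_{z\in\pi}\varphi(\theta_z\omega)\Big|\le1+\#\{e\in\pi:\tau_e<\delta\}.
\]
Apply \eqref{e:Fconv}, and let $\delta\to0$ along a sequence using \eqref{e:rare}. It follows that a.s., for all $u$ and all $x_n$ with direction $u$, the quantity $|x_n|^{-1}\sum_{z\in\Gamma(0,x_n)}\varphi(\theta_z\omega)$ converges to a deterministic limit that depends only on $u$ and $\varphi$.

The choice $\varphi=1$ gives the convergence in Theorem \ref{main2}. A countable measure determining family of functions $\varphi$, together with tightness, gives the convergence in Theorem \ref{main1}. Finally, since convergence holds along all sequences simultaneously, a diagonal argument shows that $\varrho(u)$ and $\nu_u$ are continuous in $u$.\qed

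\end{document}
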